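# Four terms of the singularity probability of a random sign matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the probability that a random $n\times n$ sign matrix is singular up to an additive error $(1/4+o(1))^n$. The best previous error was $O(n^{1+\varepsilon}2^{-n})$. This proves the second-order asymptotic proposed by Kahn, Komlós and Szemerédi, and the first four cases of a conjecture of Arratia and DeSalvo.

## 1. Introduction

### Previous results

Let $P_n$ be the probability that an $n\times n$ matrix with independent uniform $\pm1$ entries is singular. Komlós [7] initiated the study of this problem, and Kahn, Komlós and Szemerédi [6] proved $P_n=O(0.999^n)$. Tao and Vu [12] obtained $(3/4+o(1))^n$, and Bourgain, Vu and Wood [2] obtained $(1/\sqrt2+o(1))^n$. Tikhomirov [13] proved $P_n=(1/2+o(1))^n$. Jain, Sah and Sawhney [5] found sharp asymptotics for finitely supported entries that are not uniform on their support. Recently Hu, Song and Wu [4] settled the uniform case, proving in particular that
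$$P_n=2n(n-1)2^{-n}+O_\varepsilon(n^{1+\varepsilon}2^{-n}). \tag{1}$$

Kahn, Komlós and Szemerédi [6, §1.1] suggested the sharper statement
$$P_n-4\binom n2 2^{-n}\sim16\binom n4\Big(\frac38\Big)^n. \tag{2}$$
Arratia and DeSalvo [1, Conjecture 1] extended (2) to a sequence of conjectures, and proved the corresponding lower bounds.

### New results

**Theorem 1.** *We have*
$$P_n=4\binom n2\Big(\frac12\Big)^n+16\binom n4\Big(\frac38\Big)^n+64\binom n6\Big(\frac5{16}\Big)^n+256\binom n8\Big(\frac{35}{128}\Big)^n+R_n,$$
*where $|R_n|\le(1/4+o(1))^n$.*

This proves (2) and the first four assertions of [1, Conjecture 1]. The base $1/4$ is optimal, since $R_n\ge(160-o(1))\binom n54^{-n}$ by [1, Theorem 1].

We deduce Theorem 1 from a result for general integer entries. A *null vector* of a matrix $M$ is a nonzero real vector $v$ with $Mv=0$. A vector is *$m$-sparse* if it has at most $m$ nonzero coordinates.

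**Theorem 2.** *Let $\xi$ be a bounded, nonconstant, integer-valued random variable, and put $\alpha=\max_a\mathbb P(\xi=a)$. Let $M$ be an $n\times n$ matrix of independent copies of $\xi$. There is $m=m(\xi)$ such that*
$$\mathbb P\big(\det M=0,\text{ and neither $M$ nor $M^T$ has an $m$-sparse null vector}\big)\le\alpha^{2n}e^{o(n)}.$$

**Corollary 3.** *Let $X_1,\dots,X_r$ be independent and uniform in $\{\pm1\}^n$. Uniformly for $r\le n-1$, the probability that their span contains a sign vector other than $\pm X_1,\dots,\pm X_r$ is*
$$4\binom r3(3/4)^n+O\big(n^6(5/8)^n\big).$$

Odlyzko [9] obtained this main term for $r\le n-10n/\log n$, and [6] extended the range to $r\le n-C$. Our results concern exact singularity and integer entries. The papers [4, 5] also treat real entries and least singular values, which we do not.

### The method

The span of $n-1$ sign vectors contains those vectors and their negatives. So an argument that uses only the randomness of a last row stops at order $n2^{-n}$, essentially the error in (1). We gain a second factor $2^{-n+o(n)}$ from arithmetic.

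Suppose that $M$ has rank $n-1$ and that its primitive integer null vectors, $v$ on the right and $w$ on the left, are not sparse. Outside a negligible event, some $|v_j|$ is at least $2^{n-o(n)}$. Delete column $j$ and a suitable row $i$ to get a nonsingular matrix $B$. We show that row $i$ must satisfy one of $e^{o(n)}$ linear congruences determined by $B$, each of probability at most $2^{-n+o(n)}$. These congruences do not involve column $j$. That column must still be orthogonal to $w$, which costs another $2^{-n+o(n)}$.

The argument needs nearly optimal anticoncentration for all moduli at once. We prove this in Sections 3–5 by studying the kernel of a random matrix on the torus.

Several ideas come from earlier work. Lemma 5 adapts a step of Tikhomirov's inversion of randomness [13], and the perturbations in Section 4 are a continuous form of the random rounding used there. The return time $\tau$ is an analogue of the least common denominator of Rudelson and Vershynin [11]. Restricting moduli to divisors of an already exposed determinant follows Nguyen and Wood [8]; integral cokernels also appear in recent work on threshold functions [14]. The Fourier estimate in Lemma 10 follows Halász [3]. The only anticoncentration result we quote is the Kolmogorov–Rogozin inequality.

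## 2. Notation and preliminaries

Let $\xi,\alpha,M$ be as in Theorem 2, and let $n$ be large. Constants $c,C>0$ and all asymptotic notation may depend on $\xi$. Fix an integer $L$ with $|\xi|\le L$, and let $g\in[1,2L]$ be the difference of two atoms of $\xi$. Every $r\times r$ minor of $M$ has absolute value at most $L^rr!$.

The letter $X$ denotes a vector of independent copies of $\xi$, of the appropriate length. Probabilities involving $X$ are taken over $X$ alone.

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\|x\|$ be the distance from $x\in\mathbb T$ to $0$, and let $\operatorname{vol}$ be Haar probability measure. If $\xi'$ is an independent copy of $\xi$, then
$$|\mathbb Ee^{2\pi i\xi x}|^2\le1-\mathbb P(\xi-\xi'=g)(1-\cos2\pi gx).$$
Hence
$$|\mathbb Ee^{2\pi i\xi x}|\le\exp(-c\|gx\|^2). \tag{3}$$

We use the Kolmogorov–Rogozin inequality [10] in the following form. If $t>0$ and $u\in\mathbb R^n$ has at least $m$ coordinates with $|u_j|>2t$, then
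$$\mathbb P(|X\cdot u|\le t)\le C/\sqrt m. \tag{4}$$

For an integer matrix $B$ with $k$ columns, let
$$K(B)=\{\theta\in\mathbb T^k:B\theta=0\}.$$
If $B$ is square and nonsingular, then $K(B)=B^{-1}\mathbb Z^k/\mathbb Z^k$ is a group of order $|\det B|$.

For $v\in\mathbb R^n$ and $\theta\in\mathbb T^n$, put
$$\rho(v)=\max_a\mathbb P(X\cdot v=a),\qquad Q(\theta,t)=\sup_{x\in\mathbb T}\mathbb P(\|X\cdot\theta-x\|\le t),$$
$$\nu(\theta,t)=\#\{j:\|\theta_j\|>t\}.$$
We fix the parameters
$$h=\lceil n^{0.95}\rceil,\qquad N_*=\alpha^{-(n-3h)}.$$
Call $\theta\in\mathbb T^n$ **small** if $\nu(\theta,n^{-0.4})\le2h$. The **return time** $\tau(\theta)$ is the least integer $k\ge1$ such that $gk\theta$ is small. It is finite by Dirichlet's approximation theorem.

**Lemma 4.** *Uniformly over integers $1\le d\le L^nn!$, the number of prime divisors of $d$ is $O(n\log n)$, and the number of divisors of $d$ not exceeding $\alpha^{-2n}$ is $e^{o(n)}$.*

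*Proof.* There are at most $\log_2d=O(n\log n)$ prime divisors. For fixed $0<\sigma<1$, the second quantity is at most
$$\alpha^{-2\sigma n}\prod_{p\mid d}(1-p^{-\sigma})^{-1}\le\alpha^{-2\sigma n}\exp\big(O_\sigma((n\log n)^{1-\sigma})\big).$$
Since $\sigma$ is arbitrary, the claim follows. ∎

## 3. Sums with random coefficients

**Lemma 5.** *Let $f:\mathbb T\to[0,b]$ be $\Gamma$-Lipschitz, where $\Gamma\ge1$, and suppose $\int f\le\mu$. Let $1\le s\le\ell$ be integers, and let $t\ge1$ satisfy $b\alpha^{\ell-s}\le t/2$. For $\theta\in\mathbb T^\ell$, define*
$$f_0=f,\qquad f_j(x)=\mathbb E f_{j-1}(x-\xi\theta_j).$$
*Then*
$$\operatorname{vol}\{\theta:\max f_\ell>t\}\le\Gamma C^\ell(4\mu/t)^s.$$

*Proof.* Each $f_j$ is nonnegative and $\Gamma$-Lipschitz, with integral at most $\mu$.

Suppose $f_\ell(x_\ell)>t$. For $j=\ell,\dots,1$, choose an atom $a_j$ of $\xi$ maximizing $f_{j-1}(x_j-a_j\theta_j)$, and set $x_{j-1}=x_j-a_j\theta_j$. The numbers $y_j=f_j(x_j)-t/2$ satisfy
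$$b\ge y_0\ge y_1\ge\dots\ge y_\ell>t/2.$$

Say that step $j$ *branches* if some atom $a_j'\ne a_j$ has $f_{j-1}(x_j-a'_j\theta_j)>t/2$. If step $j$ does not branch, then
$$y_j\le\mathbb P(\xi=a_j)\,y_{j-1}\le\alpha y_{j-1}.$$
As $b\alpha^{\ell-s}\le t/2$, there is a set $J$ of $s$ branching steps.

Move $x_0$ by at most $1/(4\Gamma)$ to a point $z$ of a fixed grid of size $\lceil2\Gamma\rceil$. Then
$$f_{j-1}\Big(z+\sum_{i<j}a_i\theta_i+(a_j-a_j')\theta_j\Big)>t/4\qquad\text{for all }j\in J. \tag{5}$$

There are at most $\Gamma C^\ell$ choices of $z$, $J$ and the atoms. Fix one, and let $\theta$ be uniformly random. Given $\theta_1,\dots,\theta_{j-1}$, the function $f_{j-1}$ is fixed. Its argument in (5) is uniform on $\mathbb T$, because $a_j-a_j'$ is a nonzero integer. By Markov's inequality, the $j$th condition in (5) has conditional probability at most $4\mu/t$. Multiplying over $j\in J$ and summing over the choices proves the lemma. ∎

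For an integer $N\ge1$, let $\Sigma_N$ be the set of $\theta\in\mathbb T^n$ such that
$$\nu\big(gk\theta,\tfrac12n^{-0.4}\big)>2h\qquad\text{for all integers }1\le k<N, \tag{6}$$
and $Q(\theta,1/(2N))>5/N$.

**Lemma 6.** *If $N\le N_*$, then $\operatorname{vol}\Sigma_N\le\exp(-n^{1.01})$.*

*Proof.* Consider the Fejér kernel
$$F(x)=\sum_{|k|<N}\Big(1-\frac{|k|}N\Big)e^{2\pi ikx}=\frac{\sin^2\pi Nx}{N\sin^2\pi x}.$$
It satisfies $0\le F\le N$ and $\int F=1$, and its Lipschitz constant is at most $2\pi N^2\le C^n$. Also $F(x)\ge4N/\pi^2$ when $\|x\|\le1/(2N)$. For $S\subset[n]$, put
$$F_S(x)=\mathbb EF(x-X_S\cdot\theta_S).$$
If $\max F_{[n]}\le2$, then $Q(\theta,1/(2N))\le\pi^2/(2N)<5/N$. So it suffices to bound the measure of the set of $\theta$ satisfying (6) and $\max F_{[n]}>2$.

Let $\lambda=\exp(n^{0.08})$ and $I=[n-h]$. Partition $I$ into at most $n/h$ blocks, each of size at most $h$.

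*Step 1: a crude uniform bound.* For each block $J$, apply Lemma 5 to $F$ and the coordinates in $I\setminus J$, with $b=N$, $\mu=1$, $s=h$ and $t=\lambda$. Its hypothesis holds because $\ell\ge n-2h$ and $N\alpha^{n-3h}\le1$. Thus, outside a set of measure $C^n\lambda^{-h}$,
$$\max F_{I\setminus J}\le\lambda\qquad\text{for every block }J. \tag{7}$$
This implies $\int F_{I\setminus J}^2\le\lambda$ and $\max F_I\le\lambda$.

*Step 2: near-uniformity in $L^2$.* Suppose (6) and (7) hold, and let $1\le|k|<N$. More than $h$ indices $j\in I$ have $\|gk\theta_j\|>\frac12n^{-0.4}$. Some block $J$ contains at least $h^2/n\ge n^{0.9}$ of them. For this block, (3) gives
$$|\widehat{F_I}(k)|^2\le e^{-cn^{0.1}}\,|\widehat{F_{I\setminus J}}(k)|^2.$$
By Parseval's identity,
$$\int(F_I-1)^2\le e^{-cn^{0.1}}\sum_J\int F_{I\setminus J}^2\le n\lambda e^{-cn^{0.1}}\le\lambda^{-2}.$$
Consequently
$$\int|F_I-1|\le\lambda^{-1},\qquad\max|F_I-1|\le\lambda. \tag{8}$$

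*Step 3: the last $h$ coordinates.* Condition (8) depends only on $\theta_I$. Fix any $\theta_I$ satisfying it. Apply Lemma 5 to $|F_I-1|$ and the last $h$ coordinates, with $b=\lambda$, $\mu=1/\lambda$, $s=\lceil h/2\rceil$ and $t=1$. The hypothesis $\lambda\alpha^{\lfloor h/2\rfloor}\le1/2$ holds. By the triangle inequality, $\max|F_{[n]}-1|\le1$ outside a set of measure $C^n\lambda^{-h/2}$.

Altogether, $\operatorname{vol}\Sigma_N\le2C^n\lambda^{-h/2}$. The lemma follows because $h\log\lambda\ge n^{1.03}$. ∎

## 4. The kernel on the torus

**Proposition 7.** *With probability at least $1-n^{-n/10}$, both of the following hold.*

*(a) For every $\theta\in K(M)$ and every real $N$ with $1\le N\le\min(\tau(\theta),N_*)$, we have $Q(\theta,1/(4N))\le10/N$.*

*(b) If $\theta\in K(M)$ is small and $\nu(\theta,n^{-5})>100h$, then $\tau(a\theta)>N_*$ for some integer $a$.*

*Proof.* We use the following consequence of Fubini's theorem twice. Let $\Omega\subset\mathbb T^n$ be deterministic. For each $\psi\in\Omega$, let $\mathcal E(\psi)$ be an event of probability at most $\beta$. Suppose that whenever an event $\mathcal B$ occurs, $\mathcal E(\psi)$ occurs for a set of $\psi\in\Omega$ of measure at least $\gamma$. Then
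$$\mathbb P(\mathcal B)\le\beta\operatorname{vol}(\Omega)/\gamma. \tag{9}$$
Write $x_1,\dots,x_n$ for the rows of $M$.

**Part (a).** By monotonicity of $Q$, it suffices to prove the bound with $5/N$ in place of $10/N$ when $N$ is a power of two. If this fails for some $\theta$, take the least offending power of two $N\le N_*$. Then $N>5$, and
$$\tau(\theta)\ge N,\qquad Q\Big(\theta,\frac1{4N}\Big)>\frac5N,\qquad Q\Big(\theta,\frac1{2N}\Big)\le\frac{10}N. \tag{10}$$
Let $\mathcal B_N$ be the event that some $\theta\in K(M)$ satisfies (10).

Given such a $\theta$, let $\psi=\theta+u$ with $\|u\|_\infty\le1/(4LNn)$. Then $|x\cdot u|\le1/(4N)$ for all $x\in[-L,L]^n$. Also $\|gku\|_\infty\le1/(2n)$ for $1\le k<N$. Therefore $\psi$ lies in
$$\Omega=\{\psi\in\Sigma_N:Q(\psi,1/(4N))\le10/N\}.$$
Moreover, the event
$$\mathcal E(\psi)=\{\|x_i\cdot\psi\|\le1/(4N)\text{ for all }i\}$$
occurs. For fixed $\psi\in\Omega$, this event has probability at most $(10/N)^n$. By (9) and Lemma 6,
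$$\mathbb P(\mathcal B_N)\le(10/N)^n\,e^{-n^{1.01}}\,(2LNn)^n=(20Ln)^ne^{-n^{1.01}}.$$
There are $O(n)$ values of $N$, so (a) fails with probability at most $n^{-n}$.

**Part (b): rescaling.** Let $\theta\in K(M)$ be small, with $\nu(\theta,n^{-5})>100h$. Put $t_i=n^{-0.4-i/10}$, so that $t_{46}=n^{-5}$. Since $2h+46\cdot2h<100h$, there is a least $i\in\{0,\dots,45\}$ such that more than $2h$ of the numbers $\|\theta_j\|$ lie in $(t_{i+1},t_i]$. By minimality, $\nu(\theta,t_i)\le100h$.

Set $a=\lceil n^{(i+1)/10}\rceil$ and $\eta=a\theta$. Then $\nu(\eta,2n^{-0.3})\le100h$, and more than $2h$ of the numbers $\|\eta_j\|$ lie in $(n^{-0.4},2n^{-0.3}]$. For these $j$, and for $1\le k\le n^{0.3}/(4g)$,
$$\|gk\eta_j\|=gk\|\eta_j\|>n^{-0.4}.$$
Thus $\tau(\eta)>n^{0.3}/(4g)$.

Suppose now that (a) holds and (b) fails. Taking $k=\tau(\eta)$, we get an integer $k$ with $n^{0.3}/(4g)<k\le N_*$, and an element $\eta\in K(M)$, such that
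$$\nu(\eta,2n^{-0.3})\le100h,\qquad\nu(gk\eta,n^{-0.4})\le2h,\qquad Q\Big(\eta,\frac1{4k}\Big)\le\frac{10}k. \tag{11}$$
Fix $k$ in this range, and let $\mathcal B'_k$ be the event that some $\eta\in K(M)$ satisfies (11).

**Part (b): the volume estimate.** Define
$$\phi(\psi)=\mathbb E\exp(-k\|X\cdot\psi\|).$$
Fix $M$ and $\eta\in K(M)$ satisfying (11). Covering $\mathbb T$ by arcs of length $1/(2k)$ gives
$$\phi(\eta)\le\frac{20}k\sum_{l\ge0}e^{-l/2}\le\frac{60}k.$$

Let $u$ be uniform in $[-\delta,\delta]^n$, where $\delta=1/(Lk\sqrt n)$. For every $x\in[-L,L]^n$,
$$\mathbb E_u|x\cdot u|\le\frac1k,\qquad\mathbb E_ue^{k|x\cdot u|}\le2\prod_j\cosh(k\delta x_j)\le2e^{1/2}<4.$$
Hence $\mathbb E_u\phi(\eta+u)\le240/k$ and $\mathbb E_u\sum_i\|x_i\cdot(\eta+u)\|\le n/k$. By Markov's inequality, for at least half of the $u$, the point $\psi=\eta+u$ satisfies both $\phi(\psi)\le960/k$ and
$$k\sum_i\|x_i\cdot\psi\|\le4n. \tag{12}$$

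We have $\delta\le n^{-0.3}$ and $gk\delta\le n^{-0.4}$. So by (11), all but at most $102h$ coordinates of $\psi$ lie in
$$U=\{y\in\mathbb T:\|y\|\le3n^{-0.3},\ \|gky\|\le2n^{-0.4}\}.$$
The arc $\|y\|\le3n^{-0.3}$ is covered by $\lceil6gkn^{-0.3}\rceil\le10gkn^{-0.3}$ arcs of length $1/(gk)$. Each of these meets $U$ in measure at most $4n^{-0.4}/(gk)$. Therefore $\operatorname{vol}U\le40n^{-0.7}$.

Let $\Omega$ now be the set of $\psi$ with $\phi(\psi)\le960/k$ and with all but at most $102h$ coordinates in $U$. Then
$$\operatorname{vol}\Omega\le2^n(40n^{-0.7})^{n-102h}.$$
For fixed $\psi\in\Omega$, independence of the rows and Markov's inequality bound the probability of (12) by $e^{4n}\phi(\psi)^n\le(C/k)^n$. Applying (9) with $\gamma=\frac12(2\delta)^n$ gives
$$\mathbb P(\mathcal B'_k)\le C^nn^{n/2}\,n^{-0.7(n-102h)}=n^{-0.2n+o(n)},$$
uniformly in $k$. Summing over $k\le N_*\le\alpha^{-n}$ completes the proof. ∎

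## 5. Null vectors and congruences

The first consequence of Proposition 7 is an estimate of the kind proved in [13].

**Proposition 8.** *There is $m=m(\xi)\ge8$ such that, with probability at least $1-\alpha^{3n}$, either $M$ has an $m$-sparse null vector, or every null vector $v$ of $M$ satisfies $\rho(v)\le10/N_*$.*

*Proof.* Let $\mathcal U$ be the set of $100h$-sparse vectors in $(n^{-4}\mathbb Z)^n\cap[-1,1]^n$ that have at least $m$ coordinates of absolute value at least $n^{-2}$. Then $|\mathcal U|\le(Cn^5)^{100h}=e^{o(n)}$. By (4), each $u\in\mathcal U$ satisfies
$$\mathbb P(\|Mu\|_\infty\le Ln^{-3})\le(C/\sqrt m)^n.$$
Choose $m\ge8$ with $C/\sqrt m\le\alpha^4$. With probability at least $1-\alpha^{3n}$, the conclusions of Proposition 7 hold and $\|Mu\|_\infty>Ln^{-3}$ for all $u\in\mathcal U$. Assume this, and assume that $M$ has no $m$-sparse null vector.

Let $Mv=0$ with $\|v\|_\infty=1$, and put $S=\{j:|v_j|\ge n^{-2}\}$. If $|S|<m$, the columns indexed by $S$ are independent, so they contain a nonsingular $|S|\times|S|$ submatrix $M'$. We have $\|M'v_S\|_\infty\le L/n$, and the entries of $(M')^{-1}$ are bounded by $L^mm!$. This contradicts $\|v_S\|_\infty=1$. Hence $|S|\ge m$.

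Round each coordinate of $v$ towards zero to the grid $n^{-4}\mathbb Z$. The resulting vector $u$ has $\|Mu\|_\infty\le Ln^{-3}$, so $u\notin\mathcal U$. Thus more than $100h$ coordinates of $v$ have absolute value at least $n^{-4}$.

It follows that $\theta=v/\sqrt n\bmod1$ is a small element of $K(M)$ with $\nu(\theta,n^{-5})>100h$. By Proposition 7, some integer multiple $a\theta$ has $Q(a\theta,0)\le10/N_*$. Since $X\cdot v$ determines $X\cdot a\theta$, we get $\rho(v)\le10/N_*$. ∎

The second consequence holds for all moduli simultaneously.

**Proposition 9.** *There is a sequence $D_n=e^{o(n)}$ such that the following holds with probability at least $1-n^{-n/10}$. If $M$ is nonsingular and $\zeta\in K(M)$ has order $q$, then*
$$\mathbb P(X\cdot\zeta=0)\le D_n\max(1/q,\alpha^n).$$

*Proof.* Assume that $M$ is nonsingular and satisfies the conclusions of Proposition 7. Let $H$ be the group generated by $\zeta$, and put $N=\max_{\theta\in H}\tau(\theta)$. If $X\cdot\zeta=0$, then $X\cdot\theta=0$ for all $\theta\in H$. So part (a) gives
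$$\mathbb P(X\cdot\zeta=0)\le10/\min(N,N_*). \tag{13}$$
If $N>N_*$ we are done. Otherwise, part (b) shows that every small $\theta\in H$ has $\nu(\theta,n^{-5})\le100h$.

We count these small elements. Partition $\mathbb T$ into $2Ln$ equal arcs. Label each small $\theta\in H$ by a set of $100h$ indices outside which $\|\theta_j\|\le n^{-5}$, together with the arcs containing those $100h$ coordinates.

Two elements with the same label differ by the class of a real vector $u$ with $\|u\|_\infty\le1/(2Ln)$. Then $Mu\in\mathbb Z^n$ and $\|Mu\|_\infty\le1/2$, so $Mu=0$ and $u=0$. Hence the number of small elements of $H$ is at most
$$E=\binom n{100h}(2Ln)^{100h}=e^{o(n)}.$$

Every $\theta\in H$ has $gk\theta$ small for some $1\le k\le N$. Multiplication by $gk$ on $H$ has fibres of size at most $g\gcd(k,q)$. Therefore
$$q\le Eg\sum_{k=1}^N\gcd(k,q)\le EgN\cdot\#\{d:d\mid q,\ d\le N\}\le e^{o(n)}N.$$
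The last step uses Lemma 4, which applies because $q\mid\det M$. Now (13) gives the result. ∎

The next lemma will show that a large prime power cannot divide many coordinates of a primitive null vector. Write $M_J$ for the submatrix formed by the columns indexed by $J$.

**Lemma 10.** *For every $\varepsilon>0$ there is an integer $q_0$ such that the following holds with probability at least $1-\alpha^{3n}$. Whenever $J$ indexes a linearly independent set of at most $(1-\varepsilon)n$ columns of $M$, the group $K(M_J)$ has no element whose order is a prime power greater than $q_0$.*

*Proof.* Let $r$ be a large integer, and put $q_0=gL^r(r!)^2$. Let $B$ be any nonsingular square integer matrix with entries in $[-L,L]$. We first claim that if $\theta\in K(B)$ has order $q>q_0$, then
$$\mathbb P(X\cdot\theta=0)\le C/\sqrt r. \tag{14}$$

Suppose that fewer than $r$ coordinates of $g\theta$ have order greater than $r$. Then $r!\,g\theta\in K(B)$ is supported on a set $S$ with $|S|<r$. By the adjugate formula, it is annihilated by a nonzero $|S|\times|S|$ minor of $B_S$. This gives $q\le q_0$, a contradiction.

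So there is a set $R$ of $r$ indices $j$ for which $g\theta_j$ has order greater than $r$. Fourier inversion, (3) and the AM–GM inequality give
$$\begin{aligned}\mathbb P(X\cdot\theta=0)&\le\frac1q\sum_{k=1}^q\prod_{j\in R}e^{-c\|gk\theta_j\|^2}\\&\le\max_{j\in R}\frac1q\sum_{k=1}^qe^{-cr\|gk\theta_j\|^2}\le\frac1r+\int_{\mathbb R}e^{-crx^2}dx.\end{aligned}$$
This proves (14).

For every such $B$ and every prime $p$, fix an element $\theta_{B,p}\in K(B)$ of $p$-power order greater than $q_0$, if one exists. It can exist only when $p\mid\det B$.

Suppose the conclusion of the lemma fails for a set $J$ and a power of $p$. Among the nonsingular $|J|\times|J|$ submatrices of $M_J$, choose one whose determinant has least $p$-adic valuation. Call it $B$, and let $I$ be its set of rows. Since $K(M_J)\subset K(B)$, the element $\theta_{B,p}$ exists.

By Cramer's rule, every row $x$ of $M_J$ is a rational combination of the rows of $B$, with denominators prime to $p$. Hence $x\cdot\theta_{B,p}=0$.

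Now fix $I$ and $J$, and condition on $B$. There are at most $n^2$ possible primes $p$. At least $\varepsilon n$ rows lie outside $I$, and they are independent of $B$. By (14), the total failure probability is at most
$$4^nn^2(C/\sqrt r)^{\varepsilon n}.$$
This is at most $\alpha^{3n}$ if $r$ is large enough. ∎

## 6. Proof of Theorem 2

Take $m$ from Proposition 8, and fix $0<\varepsilon<1/10$. Discarding an event of probability $O(\alpha^{3n})$, we may assume the conclusions of:

- Proposition 8, for $M$ and for $M^T$;
- Proposition 9, for every $(n-1)\times(n-1)$ submatrix of $M$;
- Lemma 10, for $M^T$.

Suppose that $M$ is singular and that neither $M$ nor $M^T$ has an $m$-sparse null vector. Then every null vector $u$ of $M$ or of $M^T$ satisfies
$$\rho(u)\le\alpha^{(1-\varepsilon)n}. \tag{15}$$

### Rank at most $n-2$

For each $(n-2)\times n$ matrix $A$, fix a null vector $v_A$. If $\operatorname{rank}M\le n-2$, we can delete two rows of $M$ without changing its kernel. For the remaining matrix $A$, the vector $v_A$ satisfies (15) and is orthogonal to both deleted rows. Summing over the pair of rows and conditioning on $A$, we find that this case has probability at most
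$$n^2\alpha^{2(1-\varepsilon)n}. \tag{16}$$

### Rank $n-1$

Let $v,w\in\mathbb Z^n$ be primitive vectors with $Mv=0$ and $w^TM=0$. Put
$$T=\alpha^{-(1-3\varepsilon)n}.$$

**Step 1: choosing a row and a column.** Choose $j$ with $|v_j|=\|v\|_\infty$. The variable $X\cdot v$ takes at most $3Ln|v_j|$ values, so (15) gives
$$|v_j|\ge\alpha^{-(1-\varepsilon)n}/(3Ln). \tag{17}$$
Let $W$ be the support of $w$. Since $\rho(w)\ge\alpha^{|W|}$, (15) also gives $|W|\ge n/2$.

Let $d>q_0$ be a prime power that divides $w_i$ for some $i\in W$. Then $J=\{i:d\nmid w_i\}$ is a proper subset of $W$. As the left kernel of $M$ is spanned by $w$, the rows indexed by $J$ are independent. Also $w_J/d\bmod1$ belongs to $K((M^T)_J)$, and it has order $d$ because $w$ is primitive. By Lemma 10, $|J|>(1-\varepsilon)n$.

Thus each prime power $d>q_0$ divides $w_i$ for at most $\varepsilon n\le2\varepsilon|W|$ indices $i\in W$. With $\Lambda$ the von Mangoldt function,
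$$\frac1{|W|}\sum_{i\in W}\log\gcd(v_j,w_i)=\sum_{d\mid v_j}\Lambda(d)\frac{\#\{i\in W:d\mid w_i\}}{|W|}\le\log(q_0!)+2\varepsilon\log|v_j|.$$
By (17), some $i\in W$ therefore satisfies
$$q_1:=\frac{|v_j|}{\gcd(v_j,w_i)}\ge\frac{|v_j|^{1-2\varepsilon}}{q_0!}\ge T.$$

Let $q$ be the least divisor of $q_1$ that is at least $T$. Either $q$ is prime, or it is a product of two integers smaller than $T$. Note also that
$$qw_i\mid\operatorname{lcm}(v_j,w_i). \tag{18}$$

**Step 2: a congruence for row $i$.** For a nonsingular integer matrix $B$, let $\Delta(B)$ be the exponent of the finite abelian group $K(B)$. It is the least positive integer $\Delta$ for which $\Delta B^{-1}$ is an integer matrix. In particular, $\Delta(B)=\Delta(B^T)$ and $\Delta(B)\mid\det B$.

For each such $B$, fix an element $\zeta_B\in K(B)$ of order $\Delta(B)$, and define
$$\mathcal L(B)=\{d:\ d\mid\Delta(B),\ d\ge T,\text{ and either $d$ is prime or }d\le T^2\}.$$
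For $d\in\mathcal L(B)$, put $\zeta_{B,d}=(\Delta(B)/d)\,\zeta_B$. This element has order $d$ and depends only on $B$ and $d$.

Now let $B$ be $M$ with row $i$ and column $j$ deleted. The adjugate of $M$ is a nonzero multiple of $vw^T$, and $v_jw_i\ne0$. So $B$ is nonsingular.

Let $x$ be row $i$ without its $j$th entry, and let $y$ be column $j$ without its $i$th entry. Let $v'$ and $w'$ be $v$ and $w$ with $v_j$ and $w_i$ removed. Then
$$Bv'=-v_jy,\qquad B^Tw'=-w_ix. \tag{19}$$
By primitivity, $v'/v_j\in K(B)$ has order $|v_j|$, and $w'/w_i\in K(B^T)$ has order $|w_i|$. Hence both $v_j$ and $w_i$ divide $\Delta(B)$. By (18), we have $q\in\mathcal L(B)$, and $w_i$ divides $\Delta(B)/q$.

The second identity in (19) gives
$$w_i\,(x\cdot\zeta_B)=-w'\cdot B\zeta_B=0\quad\text{in }\mathbb T.$$
Since $w_i$ divides $\Delta(B)/q$, we conclude that $x\cdot\zeta_{B,q}=0$.

**Step 3: the probability.** For any fixed pair $(i,j)$, define $B$ and $x$ as above, and let $A$ be $M$ with column $j$ deleted. We have shown that the following three statements hold for some pair $(i,j)$.

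1. The matrix $B$ is nonsingular and satisfies the conclusion of Proposition 9.
2. We have $x\cdot\zeta_{B,q}=0$ for some $q\in\mathcal L(B)$.
3. The null vector of $A^T$, which is unique up to scaling, satisfies (15) and is orthogonal to column $j$ of $M$.

Fix $(i,j)$. Expose first $B$, then $x$, then column $j$. These are independent.

Suppose $B$ satisfies statement 1. Lemma 4 gives $|\mathcal L(B)|\le e^{o(n)}$. Since $T\le\alpha^{-(n-1)}$, the conditional probability of statement 2 is at most
$$|\mathcal L(B)|\,D_{n-1}/T\le e^{o(n)}\alpha^{(1-3\varepsilon)n}.$$
The pair $(B,x)$ determines $A$. Given this pair, statement 3 has conditional probability at most $\alpha^{(1-\varepsilon)n}$.

Summing over $(i,j)$, the case of rank $n-1$ has probability at most $e^{o(n)}\alpha^{(2-4\varepsilon)n}$. Together with (16), this proves Theorem 2, since $\varepsilon$ is arbitrary and $m$ does not depend on it. ∎

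## 7. Sparse null vectors

### Proof of Theorem 1

Let $V$ be the set of primitive $m$-sparse vectors in $\mathbb Z^n$ with entries bounded in absolute value by $L^mm!$, taking one from each pair $\pm v$. Then $|V|=O(n^m)$. By Cramer's rule, an $m$-sparse null vector of minimal support is proportional to a member of $V$. So $M$ or $M^T$ has an $m$-sparse null vector exactly when one of the $2|V|$ events
$$\{Mv=0\},\qquad\{M^Tv=0\}\qquad(v\in V)$$
occurs.

Any two of these events occur together with probability at most $\alpha^{2n-1}$. There are two cases.

- Let $v\ne v'$ lie in $V$, and choose two coordinates on which they are linearly independent. The equations $X\cdot v=X\cdot v'=0$ determine those two coordinates of $X$ from the others. So two events on the same side have joint probability at most $\alpha^{2n}$.
- Let $v,w\in V$ with $v_j\ne0$ and $w_i\ne0$. The equations $Mv=M^Tw=0$ determine the $2n-1$ entries in row $i$ and column $j$ from the other entries.

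The Bonferroni inequalities and Theorem 2 now give, for every $\xi$ as in Theorem 2,
$$\mathbb P(\det M=0)=2\sum_{v\in V}\mathbb P(X\cdot v=0)^n+O(\alpha^{2n}e^{o(n)}). \tag{20}$$

Let $\xi$ be a uniform sign, so that $\alpha=1/2$. If $v$ has nonzero coordinates with $|v_i|\ne|v_j|$, then the four numbers $\pm v_i\pm v_j$ are distinct. In that case $\mathbb P(X\cdot v=0)\le1/4$.

Every other $v\in V$ lies in $\{0,\pm1\}^n$. For $k\le m$, there are $2^{k-1}\binom nk$ such vectors with exactly $k$ nonzero entries. For these, $\mathbb P(X\cdot v=0)$ is zero when $k$ is odd, and equals $2^{-k}\binom k{k/2}$ when $k$ is even. For $k=2,4,6,\dots$ these values form the decreasing sequence
$$\frac12,\quad\frac38,\quad\frac5{16},\quad\frac{35}{128},\quad\frac{63}{256},\quad\dots$$
Only the first four exceed $1/4$. Substituting into (20) proves Theorem 1. ∎

### Proof of Corollary 3

Extend the list to $n-1$ independent uniform sign vectors, and let $A$ be the matrix with rows $X_1,\dots,X_{n-1}$. Call $A$ *exceptional* if one of the following holds:

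- its rows are dependent;
- it has an $m$-sparse null vector;
- some sign vector can be appended as a last row to produce a matrix in the event of Theorem 2.

These events have probabilities at most $P_n$, $O(n^m2^{-n})$ and $2^n(1/4+o(1))^n$ respectively. So $A$ is exceptional with probability at most $(1/2+o(1))^n$.

Suppose $A$ is not exceptional, and let $x=\sum_ic_iX_i$ be a sign vector, where $c\in\mathbb R^{n-1}$ is supported in $[r]$. Appending $x$ to $A$ gives a singular matrix whose left kernel is spanned by $(c,-1)$. This vector must be $m$-sparse, so it is proportional to a member of $V$. Thus $c$ lies in a deterministic set of size $O(n^m)$. Also, $x=\pm X_i$ exactly when $c=\pm e_i$.

For fixed $c$, the probability that $\sum_ic_iX_i$ is a sign vector is $b(c)^n$, where
$$b(c)=2\,\mathbb P\big(X\cdot(c,-1)=0\big).$$
Exclude $c=\pm e_i$. By the classification above, $b(c)=3/4$ if $c\in\{0,\pm1\}^{n-1}$ has three nonzero entries, $b(c)=5/8$ if it has five, and $b(c)\le35/64$ in all other cases. The vectors not of the first kind therefore contribute $O(n^5(5/8)^n)$.

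Up to sign, there are $4\binom r3$ vectors of the first kind. For each of them, the condition in a given coordinate fails exactly when the three signed terms are equal. Identifying signs with $\mathbb F_2$, these failure events are distinct affine subspaces of codimension two. Any two of them therefore intersect with probability at most $1/8$.

So two vectors of the first kind both give sign vectors with probability at most $(1-\frac12+\frac18)^n=(5/8)^n$. There are $O(n^6)$ such pairs, and the Bonferroni inequalities complete the proof. ∎
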